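# A KOEBE THEOREM FOR LOG CALABI–YAU SURFACES AND THE DENSITY PROPERTY

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a smooth affine surface containing a Runge Fatou–Bieberbach domain has logarithmic Kodaira dimension $-\infty$. This condition is therefore necessary for the density property, and for interpolation of arbitrary jets by holomorphic automorphisms. The proof rests on a Koebe theorem for log Calabi–Yau surfaces, which also shows that biholomorphic maps between affine ones preserve the volume form up to a constant.

## 0. Introduction

Let $\mathbf B$ be the open unit ball of $\mathbf C^2$, with coordinates $(x,y)$. A *Fatou–Bieberbach domain* in a complex surface is an open set biholomorphic to $\mathbf C^2$. A *completion* of a smooth affine surface $Y$ is a smooth projective surface $V$ with a simple normal crossing divisor $D$ such that $Y=V\setminus D$. The logarithmic Kodaira dimension $\bar\kappa(Y)\in\{-\infty,0,1,2\}$ is the Iitaka dimension of $K_V+D$.

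Buzzard and Forstneric [4] proved that automorphisms of $\mathbf C^n$ realize arbitrary nondegenerate jets along tame sequences. Varolin [22] obtained jet interpolation at a point on Stein manifolds with the *density property*, meaning that the complete holomorphic vector fields generate a dense Lie subalgebra of all holomorphic vector fields. Many affine surfaces have this property; see the survey [9].

Obstructions have been much harder to find. When $\bar\kappa(Y)=2$ there is no nondegenerate holomorphic map $\mathbf C^2\to Y$ [21]. This argument is unavailable for many surfaces with $\bar\kappa\in\{0,1\}$, which are dominated by $\mathbf C^2$ [5]. Even for $(\mathbf C^*)^2$, the published results we know concern restricted classes of maps or vector fields [2, 19]. Our main result treats all affine surfaces.

**0.1 Theorem.** *If a smooth affine surface $Y$ contains a Runge Fatou–Bieberbach domain, then $\bar\kappa(Y)=-\infty$. In particular, this holds if some holomorphic automorphism of $Y$ has an attracting fixed point, and hence if $Y$ has the density property.*

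Thus when $\bar\kappa(Y)\ge0$, not even one contracting 1-jet at a fixed point can be interpolated. Rosay and Rudin [20] asked whether a Fatou–Bieberbach domain in $\mathbf C^2$ can omit two intersecting lines. For Runge domains we settle the question for every algebraic curve.

**0.2 Corollary.** *An algebraic curve in $\mathbf C^2$ is omitted by some Runge Fatou–Bieberbach domain if and only if a polynomial automorphism maps it onto a line.*

We write $\widehat K_Y$ for the holomorphic hull of a compact set $K$ in a Stein manifold $Y$. If $Y$ is affine, it can be computed with regular functions.

**Definition.** A *log Calabi–Yau surface* is a complement $U=V\setminus D$, where $V$ is a smooth projective surface and $D\neq\emptyset$ is a simple normal crossing divisor, together with a meromorphic 2-form $\omega$ on $V$ with divisor $-D$. A domain $\Omega\subset V$ is *rationally Runge* if every compact $K\subset\Omega$ lies in an affine Zariski open set $Y\subset V$ with $\widehat K_Y\subset\Omega$.

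Examples of such surfaces are $(\mathbf C^*)^2$, the complement of $\{xy=1\}$ in $\mathbf C^2$, the complement of a smooth plane cubic, and the smooth cubic surfaces $x^2+y^2+z^2+xyz=ax+by+cz+d$. Stein Runge domains in affine open sets are rationally Runge. So is the non-Runge Fatou–Bieberbach domain of Wold [23], since it is Runge in $\mathbf C^*\times\mathbf C$.

**0.3 Theorem.** *For each log Calabi–Yau surface $(U,\omega)$ there is a constant $M$ with the following property. If $F\colon\mathbf B\to U$ is an injective holomorphic map with rationally Runge image, and $F^*\omega=h\,dx\wedge dy$, then $|h(0)|\le M$.*

For $\mathbf C^*$ and $dz/z$, the analogous statement is Koebe's theorem. In dimension two, injectivity alone is insufficient. The quotient of $\mathbf C^2$ by the lattice generated by $(R,0)$ and $(iR,1/R)$ is $(\mathbf C^*)^2$, the form $dx\wedge dy$ descends to a fixed multiple of $dz\wedge dw/zw$, and the ball of radius $R/2$ injects.

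**0.4 Theorem.** *Let $\Phi\colon U\to U'$ be a biholomorphic map between affine log Calabi–Yau surfaces. Then $\Phi^*\omega'=c\,\omega$ for a constant $c$. If $(U,\omega)=(U',\omega')$, then $|c|=1$, and $c=\pm1$ when $D$ has a node.*

The periods of $\omega$ are therefore biholomorphic invariants, up to a common factor. For instance, two smooth plane cubics with biholomorphic complements are isomorphic. The special case $U=(\mathbf C^*)^2$ is the two-dimensional case of a conjecture recorded in [9, §2]. We do not settle that conjecture in higher dimensions, nor the question of Rosay and Rudin for domains that are not rationally Runge.

Section 1 collects facts on pseudoholomorphic curves and holomorphic convexity. In section 2 we show that, for a large class of Kähler forms on $U$, every point lies on a compact special Lagrangian surface whose area is bounded independently of the Kähler form. These surfaces are pseudoholomorphic for a rotated almost complex structure, and we find them by a continuity method.

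Special Lagrangian fibrations of log Calabi–Yau surfaces were proposed by Auroux [3] and constructed for certain Ricci-flat metrics by Collins, Jacob and Lin [7]. We borrow from [7] the scheme of deforming one torus and controlling its limits by the adjunction formula. Our metrics are not Ricci-flat, and this freedom is essential.

In section 3 we prove theorem 0.3. The Runge hypothesis lets us choose a Kähler form that is Euclidean on the given ball, by a construction in the spirit of Duval and Sibony [8]. A calibrated surface through the center then has large area, as in Gromov's proof of nonsqueezing [12]. Section 4 deduces theorem 0.1 and its corollary, and section 5 proves theorem 0.4.

## 1. Pseudoholomorphic curves and holomorphic convexity

Let $J$ be a smooth almost complex structure on a 4-manifold. By a *curve* we mean a nonconstant $J$-holomorphic map from a compact connected Riemann surface, or its image. Every curve factors through a *simple* one, that is, one which is not multiply covered, of no larger genus and area. We quote the following facts from [15, Appendix E], [17] and [12, 13].

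**1.1 Proposition.**

*(a) Distinct simple curves meet in finitely many points. Distinct local branches through a point have positive local intersection number there.*

*(b) If $c_1(J)=0$, a simple curve $C$ of genus $g$ satisfies $C\cdot C=2g-2+2\delta$. Here $\delta\ge0$ is an integer that vanishes exactly when $C$ is embedded.*

*(c) Near a critical point of an injective curve, there is a topological chart in which the curve is an irreducible singular complex curve in $\mathbf C^2$.*

*(d) Let $J_k\to J$ smoothly, and let $C_k$ be $J_k$-curves of genus at most $g$ and area at most $A$ in a fixed compact set. If $p_k\in C_k$ and $p_k\to p$, then $p$ lies on a $J$-curve of genus at most $g$ and area at most $A$.*

In (d), areas are measured by a fixed symplectic form compatible with all the structures. We will also use Goodman's theorem [11]: the complement of an affine open set in a smooth projective surface supports an effective ample divisor.

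**1.2 Lemma.** *Let $K$ be a compact subset of a Stein manifold $Y$.*

*(a) If $\widehat K_Y$ lies in a set in which $K$ is relatively open, then $\widehat K_Y=K$.*

*(b) If $K=F(E)$, where $F$ is injective and holomorphic on a ball, $E$ is polynomially convex, and $\widehat K_Y$ lies in the image of $F$, then $\widehat K_Y=K$.*

*(c) Suppose $Y$ is affine and each point of $Y\setminus K$ is a zero of a regular function with no zeros on $K$. Then for every neighborhood $W$ of $K$ there is an affine open $Y'\supset K$ with $\widehat K_{Y'}\subset W$.*

*Proof.* By the Oka–Weil theorem, functions holomorphic near $\widehat K_Y$ are uniform limits there of functions in $\mathcal O(Y)$. For (a), apply this to the function equal to $0$ near $K$ and to $1$ near $\widehat K_Y\setminus K$. For (b), apply it to polynomials in $F^{-1}$.

For (c), cover $\widehat K_Y\setminus W$ by finitely many sets $\{|f_j|<\min_K|f_j|\}$ with $f_j$ regular, and remove the zeros of the $f_j$ from $Y$. ∎

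The next lemma is a rescaling argument of Bloch type.

**1.3 Lemma.** *For each $m\ge1$ there is $c_m>0$ with the following property. If $h\in\mathcal O(\mathbf B)$ and $h(0)\neq0$, there is an injective holomorphic map $\varphi\colon\rho\mathbf B\to\mathbf B$ such that*
$$\varphi^*\big(h\,(dx\wedge dy)^m\big)=(dx\wedge dy)^m,\qquad \rho^2\ge c_m|h(0)|^{1/m},$$
*and $\varphi(r\overline{\mathbf B})$ is polynomially convex for every $r<\rho$.*

*Proof.* Let $z_0$ maximize $(\frac12-|z|)^{2m}|h(z)|$ on $\frac12\overline{\mathbf B}$, and put $d=\frac12-|z_0|$. Then $d^2|h(z_0)|^{1/m}\ge\frac14|h(0)|^{1/m}$. Set $a(\zeta)=z_0+d\zeta/2$ and $k=(h\circ a)/h(z_0)$, so that $k(0)=1$ and $|k|\le4^m$ on $\mathbf B$.

By Cauchy's estimates there is $\delta>0$, depending only on $m$, such that
$$S(\zeta)=\Big(\int_0^{\zeta_1}k^{1/m}(t,\zeta_2)\,dt,\ \zeta_2\Big)$$
is defined on $\delta\mathbf B$ and satisfies $\|dS-I\|\le\frac12$. Thus $S$ is injective and its image contains $\frac\delta2\mathbf B$.

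Choose $\mu$ with $\mu^{2m}=(d/2)^{2m}h(z_0)$. Take $\varphi(w)=a(S^{-1}(w/\mu))$ and $\rho=|\mu|\delta/2$. The set $\varphi(r\overline{\mathbf B})$ is a compact sublevel set of a plurisubharmonic function on a ball, so it is polynomially convex. ∎

We write $dd^c=\frac i2\partial\bar\partial$.

**1.4 Lemma.** *Let $Y$ be an affine open subset of a smooth projective surface $V$, let $K\subset Y$ be compact, and let $u$ be a smooth strictly plurisubharmonic function on a neighborhood $W\subset Y$ of $\widehat K_Y$. Then some Kähler form on $V$ equals $dd^cu$ near $K$.*

*Proof.* There are regular functions $f_1,\dots,f_l$ on $Y$ such that $|f_j|<1$ on $K$ and $P=\{\max|f_j|\le1\}$ is a compact subset of $W$. Choose $N$ with $\sum|f_j|^{2N}<\frac14$ on $K$.

Let $H$ be a very ample divisor with support $V\setminus Y$, so large that each $f_j^N$ is a section of $\mathcal O(H)$. Let $g_i$ be a basis of the sections, viewed as functions on $Y$, and scaled so that $\sum|g_i|^2<\frac14$ on $K$. Put
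$$v=\sum|g_i|^2+\sum|f_j|^{2N}.$$
Then $dd^c\log v$ extends to a Kähler form on $V$. Also $v<\frac12$ on $K$ and $\{v\le1\}\subset P$.

Let $\theta$ be a smooth convex nondecreasing function that is constant for $t\le-\log2$ and equals $t$ for $t\ge0$. Let $\chi$ have compact support in $W$ and equal $1$ near $P$. For large $T$, the form $T\,dd^c\theta(\log v)+dd^c(\chi u)$ has the required properties. ∎

## 2. Calibrated surfaces through every point

Fix a log Calabi–Yau surface $U=V\setminus D$ with its form $\omega$. Since $K_V=-D$, the surface $V$ has no nonzero holomorphic 2-forms. By the Hodge index theorem:

$$\text{the intersection form is negative definite on }[\eta_0]^\perp\subset H^2(V,\mathbf R)\text{ for each Kähler form }\eta_0.\tag{2.1}$$

A metric on $U$ has *Poincaré type* if, in local coordinates with $D=\{z_1\cdots z_l=0\}$, it is uniformly equivalent to
$$\sum_{j\le l}\frac{|dz_j|^2}{|z_j|^2\log^2|z_j|}+\sum_{j>l}|dz_j|^2 .$$
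Such metrics are complete. Call a Kähler form $\eta$ on $U$ *admissible* if it has Poincaré type and equals $\eta_0+dd^c\phi$, with $\eta_0$ a Kähler form on $V$ and $\phi\in C^\infty(U)$. The admissible forms make up a convex set.

**Remark.** Given a Kähler form $\eta_0$ on $V$ and a compact set $K\subset U$, there is an admissible form equal to $\eta_0$ near $K$. Following [6], put $s_i=-\log\|\sigma_i\|^2>1$, where the sections $\sigma_i$ define the components of $D$. Take
$$\eta=\eta_0-\epsilon\,dd^c\Big(\chi\sum\log s_i\Big),$$
with $\chi=0$ near $K$ and $\chi=1$ near $D$. We have $-dd^c\log s_i=\frac i2\partial s_i\wedge\bar\partial s_i/s_i^2-dd^cs_i/s_i$, and $dd^cs_i$ extends smoothly to $V$. So $\eta$ is admissible for small $\epsilon>0$.

For admissible $\eta$, define $f>0$ by $f^2\eta^2=(\operatorname{Re}\omega)^2$, and let $g$ be $f$ times the Kähler metric of $\eta$. At each point, $\operatorname{Re}\omega$, $\operatorname{Im}\omega$ and $f\eta$ are the Kähler forms of a quaternionic triple of $g$-orthogonal complex structures. Let $J=J_\eta$ be the one belonging to $\operatorname{Re}\omega$.

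This structure induces the usual orientation, and $c_1(J)=0$ because the other two forms trivialize its canonical bundle. A real 2-plane is $J$-invariant exactly when $\eta$ and $\operatorname{Im}\omega$ vanish on it. Thus $J$-curves are special Lagrangian, and their $g$-area is the integral of $\operatorname{Re}\omega$.

**2.1 Proposition.** *After multiplying $\omega$ by a constant of modulus one, there is $A>0$ such that, for every admissible $\eta$, each point of $U$ lies on a $J_\eta$-curve of area at most $A$.*

The proof takes four lemmas. In the first two, $\eta_t$, $0\le t\le1$, is a segment of admissible forms and $J_t=J_{\eta_t}$.

**2.2 Lemma.** *The $J_t$-curves of area at most $A$ that meet a given compact subset of $U$ all lie in one compact subset of $U$, independent of $t$.*

*Proof.* The constants $c,C>0$ below do not depend on $t$ or on the point $p$. We claim that for each $p\in U$ there are a number $P\ge1$ and a local biholomorphism $\psi\colon\mathbf B\to U$ with $\psi(0)=p$ such that:

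1. $\psi^*\eta_t$ and $P^{-1}\psi^*g$ are within a factor $C$ of the Euclidean metric;
2. $\psi$ is at most $CP$-to-one.

Away from $D$, take coordinate balls and $P=1$. Near $D=\{z_1\cdots z_l=0\}$, put $\tau_j=-\log|z_j(p)|$ for $j\le l$ and $P=\prod\tau_j$. Define $\psi(\xi)$ by
$$z_j=z_j(p)e^{\tau_j\xi_j/2}\quad(j\le l),\qquad z_j=z_j(p)+c\,\xi_j\quad(j>l).$$
Then $\psi^*\eta_t$ is uniformly Euclidean, and the coefficient of $\psi^*\omega$ is comparable to $P$. Hence $f$ is comparable to $P$, which gives (1). Property (2) is clear from the formula.

Pull back a curve through $p$ by $\psi$. This gives a proper pseudoholomorphic curve in $\mathbf B$ through $0$. Let $a(r)$ be its area in $r\mathbf B$ for the metric $P^{-1}\psi^*g$, and let $\ell(r)$ be the length of its boundary.

The area $a(r)$ is the integral of the bounded closed form $P^{-1}\psi^*\operatorname{Re}\omega$. Fill each boundary loop by a cone with vertex on that loop. Stokes' theorem gives $a(r)\le C\ell(r)^2$, and the coarea formula gives $\ell(r)\le Ca'(r)$ for almost every $r$. Since $a(r)>0$ for $r>0$, we obtain $a(1)\ge c$. By (2), the original curve has $g$-area at least $c/C$ in $\psi(\mathbf B)$.

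The sets $\psi(\mathbf B)$ have bounded diameter in a fixed metric of Poincaré type. A connected curve of area at most $A$ therefore has bounded diameter in that metric, which is complete. ∎

**2.3 Lemma.** *A simple $J_{t_0}$-curve $L$ of genus one is embedded. Embedded $J_{t_0}$-tori homologous to $L$ fill a neighborhood of $L$, and for every $t$ near $t_0$ there is an embedded $J_t$-torus homologous to $L$.*

*Proof.* Since $\int_L\eta_{t_0}=0$, (2.1) gives $L\cdot L\le0$, with equality only if $[L]=0$ in $H_2(V,\mathbf R)$. Proposition 1.1(b) gives $L\cdot L=2\delta\ge0$. So $L$ is embedded and null-homologous in $V$ over $\mathbf R$. In particular, $\int_L\eta_t=0$ for all $t$.

We now follow McLean [16]. Identify a normal vector field $v$ with the 1-form $\alpha=\iota_v\eta_{t_0}|_L$, and let $e_\alpha=\exp v\colon L\to U$. The map
$$(t,\alpha)\mapsto(e_\alpha^*\eta_t,\ e_\alpha^*\operatorname{Im}\omega)$$
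sends small $C^{1,\gamma}$ forms to pairs of $C^{0,\gamma}$ 2-forms with integral zero. Its derivative in $\alpha$ at $(t_0,0)$ is $\alpha\mapsto(d\alpha,-d(f{*}\alpha))$.

Substituting $\alpha=f^{-1}{*}du_1+du_2$ produces two scalar elliptic equations in divergence form, so this derivative is surjective. Its kernel contains exactly one form in each class of $H^1(L,\mathbf R)$, and so has dimension two.

The implicit function theorem gives, for each $t$ near $t_0$, a two-parameter family of embedded $J_t$-tori near $L$. They are smooth by elliptic regularity. For $t=t_0$ they are pairwise disjoint, by proposition 1.1(a) and $L\cdot L=0$. By invariance of domain they fill a neighborhood of $L$. ∎

For admissible $\eta$, let $\mathcal R(\eta)$ be the union of the $J_\eta$-spheres of area at most $A$.

**2.4 Lemma.** *The set $\mathcal R(\eta)$ is closed in $U$, and its complement is connected and dense.*

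*Proof.* It is closed by lemma 2.2 and proposition 1.1(d). We show that there are only countably many simple spheres. Then $\mathcal R(\eta)$ has three-dimensional Hausdorff measure zero, and the lemma follows.

A simple sphere $C$ is Lagrangian, so $C\cdot C\le0$ by (2.1). If $C\cdot C<0$, it is the only simple curve in its homology class, by proposition 1.1(a). There are countably many such classes.

If $C\cdot C=0$, then $C$ is null-homologous in $V$ over $\mathbf R$, so it is disjoint from every other simple curve. It is not embedded, by proposition 1.1(b). Suppose there are uncountably many such spheres. Since $C^0(S^2,U)$ is separable, there are parametrizations $u_k\to u$ of such spheres, converging uniformly, with $u_k(S^2)\cap u(S^2)=\emptyset$.

If $u$ is not injective, two of its branches have positive local intersection number. This persists when one branch is replaced by the corresponding piece of $u_k$, a contradiction.

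Otherwise $u$ has a critical point. By proposition 1.1(c), in a small topological ball $N$ about the critical value, $u(S^2)$ is the cone over the link of a singular branch. This link is a nontrivial knot. Take a small disc $\Delta$ about the critical point with $u(\overline\Delta)\subset N$. For large $k$, the loop $u_k(\partial\Delta)$ is homotopic in $N\setminus u(S^2)$ to a parallel of the knot. The peripheral torus of a nontrivial knot is $\pi_1$-injective, so this loop is not contractible there. But it bounds $u_k(\Delta)$, again a contradiction. ∎

**2.5 Lemma.** *After multiplying $\omega$ by a constant of modulus one, there is an admissible $\eta$ with an embedded $J_\eta$-torus.*

*Proof.* Let $D_1$ be a component of $D$. By adjunction, $D_1$ is either an elliptic curve disjoint from the rest of $D$, or a rational curve meeting the rest in two points. In both cases the smooth locus of $D$ contains an annulus around a circle $\gamma=\{|w|=1\}$ on which the residue of $\omega$ is $\lambda\,dw/w$, with $\lambda\ne0$.

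The circle $\gamma$ has a basis of Stein neighborhoods retracting onto it. So there are coordinates $(z,w)$ near $\gamma$ with $D=\{z=0\}$ and
$$\omega=\lambda\,k(z,w)\,\frac{dz\wedge dw}{zw},\qquad k(0,w)=1.$$
Replacing $z$ by $z\exp\int_0^z(k(t,w)-1)\,dt/t$, we may assume $k=1$. Rotate $\omega$ so that $\lambda$ is real.

Embed $V$ in projective space. A generic hyperplane misses $\gamma$, and so does a generic hyperplane through any given point outside $\gamma$. Thus lemmas 1.2(c) and 1.4 give a Kähler form on $V$ equal to $dd^c(|z|^2+\log^2|w|)$ near $\gamma$. Both this form and $\operatorname{Im}\omega$ vanish on
$$L=\{|z|=r,\ |w|=1\}\tag{2.2}$$
for small $r$. The remark above makes the form admissible without changing it near $L$. ∎

*Proof of proposition 2.1.* Let $A=4\pi^2|\lambda|$ be the area of the torus (2.2). Let $\mathcal T(\eta)$ be the union of the embedded $J_\eta$-tori of area at most $A$. By lemma 2.3, this set is open.

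By lemmas 2.2 and 2.3 and proposition 1.1(d), $\mathcal T(\eta)\setminus\mathcal R(\eta)$ is closed in $U\setminus\mathcal R(\eta)$. Lemma 2.4 now gives
$$\mathcal T(\eta)\ne\emptyset\quad\Longrightarrow\quad\mathcal T(\eta)\cup\mathcal R(\eta)=U.\tag{2.3}$$

Join the form of lemma 2.5 to the given admissible form by a segment $\eta_t$. The set of $t$ with $\mathcal T(\eta_t)\neq\emptyset$ contains $0$, and it is open by lemma 2.3.

To see that it is closed, let $t_k$ in this set converge to $t$, and choose $p\notin\mathcal R(\eta_t)$. By (2.3), $p$ lies on $J_{t_k}$-curves of genus at most one and area at most $A$. By lemma 2.2 and proposition 1.1(d), it lies on such a curve for $J_t$, which we may take to be simple. This curve is not a sphere, so it is an embedded torus.

Hence $\mathcal T(\eta_1)\neq\emptyset$, and (2.3) finishes the proof. ∎

## 3. Proof of the Koebe theorem

**3.1 Lemma.** *Let $G\colon\rho\mathbf B\to U$ be an injective holomorphic map with rationally Runge image and $G^*\omega=dx\wedge dy$. Then $\pi\rho^2\le A$.*

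*Proof.* Multiplication of $\omega$ by a unimodular constant is absorbed by a rotation of $x$. Fix $r<\rho$. Apply lemma 1.4 to $K=G(r\overline{\mathbf B})$ and $u=|G^{-1}|^2$, and then the remark in section 2. We obtain an admissible $\eta$ such that $G^*\eta$ is the Euclidean Kähler form near $r\overline{\mathbf B}$.

On $r\mathbf B$ we then have $f=1$. So $G^*g$ is Euclidean there, and $G^*J_\eta$ is a constant orthogonal complex structure.

By proposition 2.1, a $J_\eta$-curve of area at most $A$ passes through $G(0)$. Its preimage in $r\mathbf B$ is a closed complex curve through the origin for this constant structure. By Lelong's inequality its area is at least $\pi r^2$. Let $r\to\rho$. ∎

*Proof of theorem 0.3.* Apply lemma 1.3 to $h$ with $m=1$, and put $G=F\circ\varphi$. By lemma 1.2(b), each set $G(r\overline{\mathbf B})$ is holomorphically convex in some affine open subset of $V$. So $G$ has rationally Runge image. Lemma 3.1 gives $|h(0)|\le A/(\pi c_1)$. ∎

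## 4. Affine surfaces containing a Runge copy of $\mathbf C^2$

Let $(V,D)$ be a completion of $Y$, and let $\sigma\ne0$ be a section of $m(K_V+D)$. By a *$\sigma$-ball of radius $\rho$* we mean an injective holomorphic map $G\colon\rho\mathbf B\to Y$ such that $G^*\sigma=(dx\wedge dy)^m$ and each $G(r\overline{\mathbf B})$, $r<\rho$, is $\mathcal O(Y)$-convex.

Suppose $Y^\circ\subset Y$ is an open set containing the image of $G$, and $Y'\to Y^\circ$ is a covering with $Y'$ Stein. Then $G$ lifts to $Y'$. The hull of a lifted closed ball lies over $G(r\overline{\mathbf B})$, so by lemma 1.2(a) the lifted closed balls are $\mathcal O(Y')$-convex.

We use the following standard facts about logarithmic Kodaira dimension.

- Logarithmic pluricanonical forms pull back to logarithmic forms, and $\bar\kappa$ is invariant under finite étale covers [14, ch. 11].
- If $\bar\kappa(Y)=1$, the moving part of a suitable multiple of $K_V+D$ defines a fibration of $V$ over a smooth curve, whose general fiber meets $Y$ in a curve with $\bar\kappa=0$ [14, 18].
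- If $D_0$ is a reduced simple normal crossing divisor on a smooth projective surface and $K+D_0$ is nef, then $K+D_0$ is semiample [10].

**4.1 Lemma.** *If $\bar\kappa(Y)\in\{0,1\}$, there is a $\sigma\ne0$ for which the radii of the $\sigma$-balls are bounded.*

*Proof.* **The case $\bar\kappa(Y)=0$.** Take any $\sigma\neq0$, with zero divisor $Z$, and put $Y^\circ=Y\setminus Z$. This surface is affine and contains every $\sigma$-ball.

Let $\mu\colon V'\to V$ be a sequence of blow-ups such that $D'=\mu^{-1}(D\cup Z)$ has simple normal crossings. Write $K_{V'}=\mu^*K_V+R$, with $R$ effective and exceptional. Then
$$K_{V'}+D'\le\mu^*(K_V+D+Z)+R\sim(m+1)\mu^*(K_V+D)+R.$$
Hence $\bar\kappa(Y^\circ)=0$.

Let $Y'\to Y^\circ$ be a connected finite étale cover on which $\sigma=\omega^m$ for a 2-form $\omega$. Then $Y'$ is affine, $\bar\kappa(Y')=0$, and $\omega$ is logarithmic and has no zeros on $Y'$. On a completion of $Y'$, write
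$$\operatorname{div}\omega=Z_0-D_0,$$
where $Z_0$ and $D_0$ are effective, supported in the boundary, and without common components. The divisor $D_0$ is reduced, and $K+D_0\sim Z_0$ has Iitaka dimension zero.

If $Z_0$ is not nef, it has a component $E$ with $Z_0\cdot E<0$. Then $E^2<0$ and $K\cdot E=Z_0\cdot E-D_0\cdot E<0$. So $E$ is a $(-1)$-curve, and the same equation forces $D_0\cdot E=0$. Contract $E$. This changes neither $Y'$, nor a neighborhood of $D_0$, nor the Iitaka dimension.

After finitely many contractions $Z_0$ is nef, hence semiample, hence zero. Thus $Y'$ is an affine open subset of a smooth projective surface on which $\operatorname{div}\omega=-D_0$.

A $\sigma$-ball lifts to $Y'$, and after a rotation the lift pulls $\omega$ back to $dx\wedge dy$. If $D_0\neq\emptyset$, lemma 3.1 bounds its radius. If $D_0=\emptyset$, the radius is bounded because the lift is injective and $\int\omega\wedge\bar\omega<\infty$.

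**The case $\bar\kappa(Y)=1$.** Let $\pi\colon V\to\Gamma$ be the fibration described above. Since $Y$ is affine, the general fiber in $Y$ is $\mathbf C^*$. Choose a finite set $S\subset\Gamma$ of at least three points such that, over $\Gamma^\circ=\Gamma\setminus S$, the map $\pi$ is a $\mathbf P^1$-bundle and $D$ is an unramified double section.

Some multiple of $K_V+D$ dominates the pullback of an ample divisor on $\Gamma$. So for some even $m$ there is a section $\sigma\neq0$ of $m(K_V+D)$ vanishing on the divisor $\pi^*S$. Every $\sigma$-ball lies in $Y^\circ=Y\cap\pi^{-1}(\Gamma^\circ)$. In a local trivialization there,
$$\sigma=\tau(t)\,(dt\wedge dw/w)^m,$$
and $\tau\,dt^m$ is a globally defined holomorphic $m$-differential on $\Gamma^\circ$.

Let $t$ be a coordinate centered at a point of $S$. Then $\sigma/t$ is logarithmic near the fiber. Its residue on a horizontal component of $D$ is the pullback of $t^{-1}\tau\,dt^m$, and has poles of order at most $m$. It follows that $\tau$ has a pole of order at most $m-1$. Hence $|\tau|^{1/m}|dt|$ is at most a constant $C$ times the Poincaré metric of $\Gamma^\circ$.

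Over the universal cover $\Delta\to\Gamma^\circ$ the bundle becomes $\Delta\times\mathbf C^*$. Lift a $\sigma$-ball to a map $(G_1,G_2)\colon\rho\mathbf B\to\Delta\times\mathbf C^*$, choosing the cover so that $G_1(0)=0$. The coefficient of $dG_1\wedge dG_2/G_2$ at $0$ then has modulus at least $1/C$.

The map $(t,w)\mapsto(t+2,w)$ embeds $\Delta\times\mathbf C^*$ as a Runge domain in $(\mathbf C^*)^2$. Theorem 0.3 for $(\mathbf C^*)^2$ gives $\rho^2\le2CM$. ∎

*Proof of theorem 0.1.* Let $F\colon\mathbf C^2\to Y$ be injective with Runge image. Then $F$ takes polynomially convex compact sets to $\mathcal O(Y)$-convex sets. By [21], $\bar\kappa(Y)\ne2$.

Suppose $\bar\kappa(Y)\in\{0,1\}$, and take $\sigma$ from lemma 4.1. Choose $p$ at which $F^*\sigma\ne0$. Applying lemma 1.3 to the pullback of $\sigma$ by $z\mapsto F(p+Rz)$, with $R\to\infty$, gives $\sigma$-balls of arbitrarily large radius. This contradiction shows that $\bar\kappa(Y)=-\infty$.

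The basin of an attracting fixed point of an automorphism is biholomorphic to $\mathbf C^2$ [20, Appendix]. It is Runge, being an increasing union of preimages of a small Runge ball. The density property provides such an automorphism [22]. ∎

*Proof of corollary 0.2.* Suppose a Runge Fatou–Bieberbach domain omits the curve $C=\{P=0\}$. It is then Runge in $Y=\mathbf C^2\setminus C$, so $\bar\kappa(Y)=-\infty$. By the theorem of Fujita, Miyanishi and Sugie [18], $Y$ has a Zariski open subset of the form $\Gamma\times\mathbf C$.

The polynomial $P$ has no zeros on the curves $\{b\}\times\mathbf C$, so it is constant on each of them. A general one lies in a smooth fiber of $P$, and is therefore a closed embedded line. By the Abhyankar–Moh theorem [1], we may assume it is $\{x=0\}$.

The function $x$ has no zeros on the other curves, so it is constant on each of them too. Thus $P$ depends only on $x$, and $C$ is a union of parallel lines. By Picard's theorem there is only one.

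Conversely, consider the automorphisms $(x,\,y+a(x-1))$, $(xe^{by},\,y)$ and $(x,\,cy)$, with $c\ne0$. They preserve $\{x=0\}$ and fix $(1,0)$, and their derivatives at $(1,0)$ generate $GL_2(\mathbf C)$. Some composition therefore has an attracting fixed point there. Its basin omits $\{x=0\}$. ∎

## 5. Biholomorphic maps and the volume form

We first show that on an affine surface the bound of theorem 0.3 is attained everywhere, up to a constant factor.

**5.1 Lemma.** *Let $(U,\omega)$ be an affine log Calabi–Yau surface. There is $c_0>0$ such that each $p\in U$ is the center of an injective holomorphic map $F_p\colon\mathbf B\to U$ with $|F_p^*\omega/dx\wedge dy|(0)\ge c_0$, for which all sets $F_p(r\overline{\mathbf B})$, $r<1$, are $\mathcal O(U)$-convex.*

*Proof.* By compactness it suffices to treat $p$ near a given point $q\in V$. We first find regular functions $f_1,f_2$ on $U$, without zeros in $U$ near $q$, such that $d\log f_1\wedge d\log f_2$ is a nonvanishing holomorphic multiple of $\omega$ near $q$.

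- If $q\in U$, take regular local coordinates and add constants.
- If $q$ is a smooth point of $D$, let $H$ be very ample with support $D$. Take sections of $\mathcal O(H)$ that do not vanish at $q$ and whose ratio is a local coordinate on $D$. View them as functions on $U$.
- If $q$ is a node, choose two very ample divisors with support $D$ whose pairs of multiplicities at $q$ are linearly independent. This is possible because ampleness is an open condition. Take a section of each that does not vanish at $q$.

Write $D=\{z_1\cdots z_l=0\}$ near $q$, and use $\log z_j$ for $j\le l$ and $z_j$ for $j>l$ as coordinates. In these coordinates $(\log f_1,\log f_2)$ has bounded first and second derivatives, and its Jacobian is bounded away from zero.

Hence there is $\delta>0$, independent of $p$ near $q$, such that
$$\Psi_p=\delta^{-1}\big(f_1/f_1(p)-1,\ f_2/f_2(p)-1\big)$$
maps a neighborhood of $p$ biholomorphically onto $\mathbf B$. Let $F_p$ be the inverse. Its Jacobian has the required lower bound. The set $F_p(r\overline{\mathbf B})$ is relatively open in $\{|\Psi_p|\le r\}$, which contains its hull. Lemma 1.2(a) completes the proof. ∎

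*Proof of theorem 0.4.* Write $\Phi^*\omega'=k\,\omega$. Each map $\Phi\circ F_p$ has rationally Runge image, since $\Phi$ preserves holomorphic convexity. Theorem 0.3 gives $c_0|k(p)|\le M'$ for every $p\in U$. So $k$ extends holomorphically to $V$ and is a constant $c$.

If $\Phi$ is an automorphism, the same bound holds for all its positive and negative iterates. Hence $|c|=1$.

Suppose also that $D$ has a node. Since $D$ supports an ample divisor, it is connected, and by adjunction it is a cycle of rational curves. The image of $H_2(U,\mathbf Q)$ in $H_2(V,\mathbf Q)$ is orthogonal to that ample divisor. By (2.1), the radical of the intersection form on $H_2(U,\mathbf Q)$ is therefore the kernel of the map to $H_2(V,\mathbf Q)$.

This kernel is a quotient of $H_3(V,U;\mathbf Q)\cong H^1(D,\mathbf Q)\cong\mathbf Q$. It contains the class of the torus $L$ in (2.2), which is nonzero because $\int_L\omega\neq0$. Since $\Phi_*$ preserves the radical and the integral lattice, $\Phi_*[L]=\pm[L]$. Integrating $\omega$ gives $c=\pm1$. ∎

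**Remark.** Let $D\subset\mathbf P^2$ be a smooth cubic. The homology sequence of the pair $(\mathbf P^2,U)$ shows that the tube map $H_1(D,\mathbf Z)\to H_2(U,\mathbf Z)$ is an isomorphism. The periods of $\omega$ are thus $2\pi i$ times the periods of its residue on $D$. By theorem 0.4, the complex manifold $U$ determines this lattice up to scale, and hence determines $D$.

## References

1. Abhyankar, S., Moh, T.: Embeddings of the line in the plane. J. Reine Angew. Math. **276**, 148–166 (1975)
2. Andersén, E.: Complete vector fields on $(\mathbf C^*)^n$. Proc. Amer. Math. Soc. **128**, 1079–1085 (2000)
3. Auroux, D.: Mirror symmetry and T-duality in the complement of an anticanonical divisor. J. Gökova Geom. Topol. **1**, 51–91 (2007)
4. Buzzard, G., Forstneric, F.: An interpolation theorem for holomorphic automorphisms of $\mathbf C^n$. J. Geom. Anal. **10**, 101–108 (2000)
5. Buzzard, G., Lu, S.: Algebraic surfaces holomorphically dominable by $\mathbf C^2$. Invent. Math. **139**, 617–659 (2000)
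6. Carlson, J., Griffiths, P.: A defect relation for equidimensional holomorphic mappings between algebraic varieties. Ann. of Math. **95**, 557–584 (1972)
7. Collins, T., Jacob, A., Lin, Y.-S.: Special Lagrangian submanifolds of log Calabi–Yau manifolds. Duke Math. J. **170**, 1291–1375 (2021)
8. Duval, J., Sibony, N.: Polynomial convexity, rational convexity, and currents. Duke Math. J. **79**, 487–513 (1995)
9. Forstnerič, F., Kutzschebauch, F.: The first thirty years of Andersén–Lempert theory. Anal. Math. **48**, 489–544 (2022)
10. Fujita, T.: Fractionally logarithmic canonical rings of algebraic surfaces. J. Fac. Sci. Univ. Tokyo **30**, 685–696 (1984)
11. Goodman, J.: Affine open subsets of algebraic varieties and ample divisors. Ann. of Math. **89**, 160–183 (1969)
12. Gromov, M.: Pseudo holomorphic curves in symplectic manifolds. Invent. Math. **82**, 307–347 (1985)
13. Hummel, C.: *Gromov's Compactness Theorem for Pseudo-holomorphic Curves.* Birkhäuser, Basel 1997
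14. Iitaka, S.: *Algebraic Geometry.* Springer, New York 1982
15. McDuff, D., Salamon, D.: *J-holomorphic Curves and Symplectic Topology*, 2nd ed. Amer. Math. Soc., Providence 2012
16. McLean, R.: Deformations of calibrated submanifolds. Comm. Anal. Geom. **6**, 705–747 (1998)
17. Micallef, M., White, B.: The structure of branch points in minimal surfaces and in pseudoholomorphic curves. Ann. of Math. **141**, 35–85 (1995)
18. Miyanishi, M.: *Open Algebraic Surfaces.* Amer. Math. Soc., Providence 2001
19. Nishimura, Y.: Applications holomorphes injectives à jacobien constant de deux variables. J. Math. Kyoto Univ. **26**, 697–709 (1986)
20. Rosay, J.-P., Rudin, W.: Holomorphic maps from $\mathbf C^n$ to $\mathbf C^n$. Trans. Amer. Math. Soc. **310**, 47–86 (1988)
21. Sakai, F.: Kodaira dimensions of complements of divisors. In: *Complex Analysis and Algebraic Geometry*, pp. 239–257. Iwanami Shoten, Tokyo 1977
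22. Varolin, D.: The density property for complex manifolds and geometric structures II. Internat. J. Math. **11**, 837–847 (2000)
23. Wold, E. F.: A Fatou–Bieberbach domain in $\mathbf C^2$ which is not Runge. Math. Ann. **340**, 775–780 (2008)
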